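# The altitude of the complete graph is sublinear

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1971 Chvátal and Komlós asked for the largest integer $f(K_n)$ such that every ordering of the edges of $K_n$ contains an increasing path with $f(K_n)$ edges. The prevailing conjecture has been that $f(K_n)$ is linear in $n$. We disprove this conjecture and determine $f(K_n)$ up to one logarithmic factor:
$$\Omega\!\left(\frac{n}{\log^2 n}\right)\le f(K_n)\le O\!\left(\frac{n}{\log n}\right).$$
The best previous bounds were $n/2^{O(\sqrt{\log n\log\log n})}$ and $(1/2+o(1))n$. We also prove that every edge-ordered $d$-regular graph, on any number of vertices, has an increasing path of length $\Omega(d/\log^3 d)$.

## 1. Introduction

Graphs are finite and simple. A path has no repeated vertices, and a trail has no repeated edges. Given a total order on the edges, a path or trail is *increasing* if it traverses its edges in increasing order. The *altitude* $f(G)$ is the largest $\ell$ such that every edge-ordering of $G$ contains an increasing path with $\ell$ edges.

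Typical orderings of $K_n$ are understood. Martinsson [9], proving a conjecture of Lavrov and Loh [8], showed that almost every ordering has an increasing Hamiltonian path. We study the original worst-case question of Chvátal and Komlós [6].

### Previous results

Graham and Kleitman [7] proved $\Omega(\sqrt n)\le f(K_n)\le 3n/4+O(1)$. The best upper bound has been
$$f(K_n)\le (1/2+o(1))n,$$
proved by Calderbank, Chung and Sturtevant [5] in 1984.

Rödl [11] showed that $f(G)=\Omega(\sqrt d)$ for every graph of average degree $d$. Milans [10] proved $f(K_n)=\Omega((n/\log n)^{2/3})$. The best lower bound has been that of Bucić, Kwan, Pokrovskiy, Sudakov, Tran and Wagner [4]: if $G$ has $n$ vertices and average degree $d\ge2$, then
$$f(G)\ge d\big/2^{O(\sqrt{\log d\,\log\log n})}.$$

The authors of [4] describe $f(K_n)=\Omega(n)$ as the prevailing conjecture, and repeat the question from [5] of whether $f(K_n)=(1/2-o(1))n$. They also ask whether Rödl's bound can be improved when $d$ is very small compared with $n$.

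### New results

Our first theorem disproves the linear conjecture.

**Theorem 1.** $\displaystyle f(K_n)\le (16+o(1))\frac{n}{\log_2 n}$.

The second shows that Theorem 1 is sharp up to a factor $O(\log n)$.

**Theorem 2.** If $G$ has $n$ vertices and average degree $d\ge 1$, then
$$f(G)+1\ge \frac{d}{4e\,(1+\ln d)\ln n}.$$
In particular, $f(K_n)\ge \left(\frac1{4e}-o(1)\right)n/\ln^2 n$.

The third has no dependence on the number of vertices.

**Theorem 3.** If $G$ has average degree $d\ge1$ and maximum degree $\Delta$, then
$$f(G)+1\ge \frac{d}{384\,\ln(4\Delta)\,(\log_2 2\Delta)^2}.$$

So the least altitude of a $d$-regular graph lies between $\Omega(d/\log^3d)$ and $O(d/\log d)$. This answers the question about Rödl's bound for regular graphs, and more generally whenever $\Delta\le d^{O(1)}$.

### Methods

For Theorem 1 we use a recursive halving construction like that of [5], but we choose the halves independently at random in every block. The blocks that contain a given vertex and are available to a given increasing trail then behave like a critical branching process. Such a process survives $r$ generations with probability $O(1/r)$, which gives the logarithmic saving.

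The lower bounds do not use the height tables of [4, 10]. Instead, each vertex carries a probability distribution on the increasing paths ending there. These distributions are equilibria of a single congestion game on the tree of all increasing paths. A comparison principle shows that, for each edge $uv$, either $u$ is likely to lie on the random path of $v$ or vice versa. It then suffices to show that the distributions change little as edges are added. We arrange this by choosing the game through a fixed-point argument.

The equilibria are Wardrop equilibria, and the potential in Section 5 is that of Beckmann, McGuire and Winsten [2]. Stabilising a distribution on a tree by a regulariser is an idea from online algorithms; see Bubeck, Coester and Rabani [3] and especially Bai, Coester and Cosson [1]. A power regulariser with a logarithmically small parameter also appears in [12]. We use no results from these works. Beyond elementary inequalities, we need only Hoeffding's inequality and Brouwer's fixed-point theorem.

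## 2. The upper bound

**Proposition 4.** Let $A,B$ be disjoint sets with $|A|+|B|=n$, and let $r\ge1$ be an integer. The complete bipartite graph between $A$ and $B$ has an edge-ordering with the following property. For every increasing trail there is a set of at most
$$\frac{2n}{r+2}+2^r\sqrt n$$
vertices that meets every edge of the trail.

**Proof.** Put $h=2r$.

*The ordering.* Consider words of length at most $h$ over the ordered four-letter alphabet
$$(0,0)<(1,1)<(0,1)<(1,0).$$
For each word $w$ of length less than $h$ and each vertex $x$, choose an independent fair bit $\xi_w(x)$. Set $A_\varnothing=A$ and $B_\varnothing=B$, and define recursively
$$A_{w(i,j)}=\{x\in A_w:\xi_w(x)=i\},\qquad B_{w(i,j)}=\{x\in B_w:\xi_w(x)=j\}.$$
Let $E_w$ be the set of edges between $A_w$ and $B_w$. The four sets $E_{w(i,j)}$ partition $E_w$, so the sets $E_z$ with $|z|=h$ partition all the edges. Order these sets lexicographically by $z$, and order the edges within each set arbitrarily.

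*Skeletons.* A *skeleton* is a set $S$ of words of length at most $h$ such that:

- $S$ contains $\varnothing$ and is closed under taking prefixes;
- for each $w\in S$ with $|w|<h$, the set $S$ contains exactly one of $w(0,0),w(1,1)$ and exactly one of $w(0,1),w(1,0)$.

A skeleton is thus a complete binary tree of height $h$. There are $4^{2^h-1}$ skeletons, and they do not depend on the random bits.

Let $T$ be an increasing trail. For any $w$, the set $E_{w(0,0)}\cup E_{w(1,1)}$ is an interval of the ordering, so the edges of $T$ in this set are consecutive along $T$. Since $E_{w(0,0)}$ and $E_{w(1,1)}$ have no vertex in common, $T$ uses edges from at most one of them. The same holds for $E_{w(0,1)}$ and $E_{w(1,0)}$. Choosing children from the root downwards, we obtain a skeleton $S$ with
$$E(T)\subseteq\bigcup_{z\text{ a leaf of }S}E_z. \tag{1}$$

*A cover for each skeleton.* Fix a skeleton $S$. At each internal node of $S$, the two letters leading to its children agree in exactly one coordinate. Say the node has *type $A$* if they agree in the first coordinate, and *type $B$* otherwise.

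Call a leaf an *$A$-leaf* if at least $r$ of its $2r$ proper prefixes have type $A$. Otherwise call it a *$B$-leaf*; it then has at least $r$ proper prefixes of type $B$. Put
$$C(S)=\bigcup_{z\text{ an }A\text{-leaf}}A_z\ \cup\bigcup_{z\text{ a }B\text{-leaf}}B_z .$$
This set meets every edge on the right side of (1). We claim that every vertex $x$ satisfies
$$\Pr(x\in C(S))\le \frac2{r+2}. \tag{2}$$

The two sides are treated identically, so assume $x\in A$. For $w\in S$ and an integer $s\ge0$, consider the leaves $z$ of $S$ extending $w$ such that the route from $w$ to $z$ contains at least $s$ internal nodes of type $A$, counting $w$ itself. Let $q(w,s)$ be the probability, conditional on $x\in A_w$, that $x\in A_z$ for some such leaf. We prove
$$q(w,s)\le \frac2{s+2}$$
by induction from the leaves. This is trivial if $s=0$ or if $w$ is a leaf. Otherwise, let $w_1,w_2$ be the children of $w$ in $S$.

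If $w$ has type $B$, then $x$ enters exactly one of $A_{w_1},A_{w_2}$, each with probability $1/2$. So $q(w,s)$ is the average of $q(w_1,s)$ and $q(w_2,s)$, and the bound follows.

If $w$ has type $A$, then $x$ enters both sets with probability $1/2$, and otherwise enters neither. The bits in the two subtrees are independent, so
$$q(w,s)\le\frac12\left(1-\Big(1-\frac2{s+1}\Big)^2\right)=\frac{2s}{(s+1)^2}\le\frac2{s+2}.$$
Taking $w=\varnothing$ and $s=r$ gives (2).

*The union bound.* For fixed $S$, the event $x\in C(S)$ depends only on the bits of $x$. These $n$ events are therefore independent. Hoeffding's inequality states that a sum of $n$ independent indicators exceeds its mean by at least $\tau$ with probability at most $e^{-2\tau^2/n}$. Hence
$$\Pr\left(|C(S)|>\frac{2n}{r+2}+2^r\sqrt n\right)\le e^{-2\cdot 2^h}.$$
Since $4^{2^h-1}e^{-2\cdot2^h}<1$, some choice of the bits gives the required bound on $|C(S)|$ for all skeletons at once. By (1), this proves the proposition. ∎

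**Proof of Theorem 1.** A vertex meets at most two edges of a path. Proposition 4 with $r=\lfloor\frac12\log_2n-2\log_2\log_2n\rfloor$ therefore gives
$$f(K_{\lfloor n/2\rfloor,\lceil n/2\rceil})\le(8+o(1))\frac n{\log_2n}.$$

Split the vertices of $K_n$ into two halves, and put all edges inside the halves before all edges between them. An increasing path then consists of a path inside one half followed by a path in the bipartite graph. Ordering each of the three parts optimally, and using that $f$ is monotone under taking subgraphs, we get
$$f(K_n)\le f(K_{\lceil n/2\rceil})+(8+o(1))\frac n{\log_2n}.$$

Apply this $j=\lceil2\log_2\log_2n\rceil$ times. The sizes $n_i=\lceil n/2^i\rceil$, for $0\le i<j$, sum to at most $2n+j$ and satisfy $\log_2n_i=(1-o(1))\log_2n$ uniformly. The remaining term is $f(K_{n_j})\le n_j=o(n/\log n)$. The theorem follows. ∎

## 3. Equilibria on the tree of increasing paths

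From now on, fix an edge-ordered graph $G$ with $n$ vertices and $m\ge1$ edges. Let $k$ be the largest number of **vertices** in an increasing path. We must bound $d=2m/n$ in terms of $k$.

Let $\mathcal T$ be the set of all increasing paths, regarded as nonempty sequences of vertices. Single vertices are included. Write $a\preceq b$ if $a$ is a prefix of $b$. Adding the empty sequence $\varnothing$ as a root turns $\mathcal T$ into a rooted tree. For $a\in\mathcal T$, let $|a|$ be its number of vertices, $\ell(a)$ its last vertex, and $a^-$ its parent. Sums over $a$ range over $\mathcal T$, and so exclude the root, unless stated otherwise.

For a probability measure $\mu$ on $\mathcal T$, put
$$\mu[a]=\mu\{P:a\preceq P\}.$$
Then $\sum_a\mu[a]=\mathbb E_\mu|P|\le k$.

For each ordered pair $(v,u)$ of adjacent vertices, let $\mathcal A_{v,u}$ be the set of increasing paths that end at $v$ and use no edge later than $vu$. These families have three properties.

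1. Each $\mathcal A_{v,u}$ is a nonempty antichain under $\preceq$, since it contains $(v)$ and a path visits $v$ only once.
2. For fixed $v$, the families $\mathcal A_{v,u}$ are nested, and grow as the edge $vu$ increases.
3. If $P\in\mathcal A_{u,v}$ and $v\notin P$, then the extension $Pv$ belongs to $\mathcal A_{v,u}$.

A *reward system* assigns to each $a\in\mathcal T$ a nonincreasing function $\phi_a:[0,1]\to(0,\infty]$ that is finite on $(0,1]$. The *score* of a path $P$ under $\mu$ is
$$s_\mu(P)=\sum_{a\preceq P}\phi_a(\mu[a]),$$
and we set $s_\mu(\varnothing)=0$. A probability measure $\mu$ on a family $\mathcal A\subseteq\mathcal T$ is an *equilibrium* with *value* $\lambda<\infty$ if $s_\mu(P)\le\lambda$ for every $P\in\mathcal A$, with equality whenever $\mu(P)>0$.

**Lemma 5 (comparison).** Fix a reward system and an edge $uv$. Let $\mu$ and $\nu$ be equilibria on $\mathcal A_{u,v}$ and $\mathcal A_{v,u}$ respectively. Then
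$$\mu\{P:v\in P\}+\nu\{P:u\in P\}\ge1.$$

**Proof.** Let $\lambda_\mu,\lambda_\nu$ be the two values, and put
$$W=\{a\in\mathcal T\cup\{\varnothing\}:\ s_\mu(a)-\lambda_\mu>s_\nu(a)-\lambda_\nu\}.$$
Telescoping $\mathbf 1_W$ along the prefixes of each path gives
$$\mu(W)-\nu(W)=\sum_a(\mu[a]-\nu[a])\big(\mathbf 1_W(a)-\mathbf 1_W(a^-)\big).$$
Every term is nonpositive:

- If $\mu[a]>\nu[a]$, then $\phi_a(\mu[a])\le\phi_a(\nu[a])$. So $a^-\notin W$ implies $a\notin W$.
- If $\mu[a]<\nu[a]$, then $\phi_a(\mu[a])\ge\phi_a(\nu[a])$, and the latter is finite. So $a^-\in W$ implies $a\in W$.

Thus $\mu(W)\le\nu(W)$.

Suppose $\mu(P)>0$ and $v\notin P$. By property 3 and positivity of the rewards, $s_\nu(P)<s_\nu(Pv)\le\lambda_\nu$. As $s_\mu(P)=\lambda_\mu$, we have $P\in W$. Symmetrically, if $\nu(P)>0$ and $u\notin P$, then $P\notin W$. Therefore
$$\mu\{P:v\notin P\}\le\mu(W)\le\nu(W)\le\nu\{P:u\in P\}.\qquad∎$$

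A path contains $u$ exactly when one of its prefixes ends at $u$, and that prefix is unique. So $\mu\{P:u\in P\}=\sum_{a:\ell(a)=u}\mu[a]$. Summing Lemma 5 over all edges gives the following.

**Corollary 6.** Fix a reward system, and let $\mu_{v,u}$ be an equilibrium on $\mathcal A_{v,u}$ for every ordered adjacent pair $(v,u)$. Then
$$m\le\sum_a\ \sum_{v\sim\ell(a)}\mu_{v,\ell(a)}[a]\le\sum_v\sum_a\max_{u\sim v}\mu_{v,u}[a]. \tag{3}$$

Here $\sim$ denotes adjacency, and an empty maximum is zero.

## 4. Proof of Theorem 2

### 4.1. Explicit equilibria

Fix $p>1$ and positive weights $(\omega_a)_{a\in\mathcal T}$, and set $\omega_\varnothing=0$. We use the rewards
$$\phi_a(x)=\omega_a\,x^{-1/p}\qquad(a\in\mathcal T).$$

Let $\mathcal A\subseteq\mathcal T$ be a nonempty antichain. Call a node, possibly the root, *active* if it is a prefix of a member of $\mathcal A$. Working from the leaves to the root, define
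$$N(a)=\Big(\sum_{c\text{ child of }a}V(c)^p\Big)^{1/p},\qquad V(a)=\begin{cases}\omega_a+N(a)&\text{if }a\text{ is active},\\0&\text{otherwise}.\end{cases}$$
Put $\lambda=V(\varnothing)=N(\varnothing)$. An active node $a$ has $N(a)=0$ exactly when $a\in\mathcal A$.

Start at the root. From a node $a$, move to its child $c$ with probability $(V(c)/N(a))^p$, and stop on reaching $\mathcal A$. Let $\mu$ be the law of the final node. It depends continuously on the weights. For an active child $c$ of $a$,
$$\mu[c]=\mu[a]\,(V(c)/N(a))^p. \tag{4}$$

For each active node $a$, including the root, put $y(a)=\mu[a]^{-1/p}V(a)$. By (4), every active child $c$ of $a$ satisfies
$$y(c)=\mu[a]^{-1/p}N(a). \tag{5}$$
The right side equals $\lambda$ if $a=\varnothing$, and equals $y(a)-\phi_a(\mu[a])$ otherwise. Also $y(P)=\phi_P(\mu[P])$ for $P\in\mathcal A$. Consequently
$$y(a)=\sum_{a\preceq b\preceq P}\phi_b(\mu[b])\qquad\text{whenever }\varnothing\ne a\preceq P\in\mathcal A. \tag{6}$$

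Taking $|a|=1$ shows that $s_\mu(P)=\lambda$ for all $P\in\mathcal A$. So $\mu$ is an equilibrium with value $\lambda$. Averaging the score over $P$ gives
$$\lambda=\sum_a\omega_a\,\mu[a]^{1-1/p}. \tag{7}$$

### 4.2. Stability

Write $H_k=1+\frac12+\dots+\frac1k$ and $x_+=\max(x,0)$.

**Lemma 7.** Let $\mathcal A\subseteq\mathcal A'$ be nonempty antichains. Apply the construction above to both with the same weights, using primes for the objects belonging to $\mathcal A'$. If $\phi_a(\mu'[a])\ge1$ for all $a\in\mathcal T$, then
$$\sum_a(\mu'[a]-\mu[a])_+\le pH_k(\lambda'-\lambda).$$

**Proof.** By induction from the leaves, $V\le V'$ and $N\le N'$. Nodes that are not $\mathcal A'$-active contribute nothing, so we consider only $\mathcal A'$-active nodes. For these, including the root, define
$$\rho(a)=1-\left(\frac{V(a)}{V'(a)}\right)^p\in[0,1],\qquad D(a)=y'(a)\,\mu'[a]\,\rho(a).$$

*Step 1: for $a\neq\varnothing$ we have $(\mu'[a]-\mu[a])_+\le D(a)/y'(a)$.*

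If $a$ is not $\mathcal A$-active, then $\rho(a)=1$ and this is clear. Otherwise, multiplying (4) along the prefixes of $a$ gives
$$\frac{\mu[a]}{V(a)^p}=\lambda^{-p}\prod_{\varnothing\ne b\prec a}\left(1+\frac{\omega_b}{N(b)}\right)^p.$$
The right side does not increase when $\lambda,N$ are replaced by $\lambda',N'$. So $\mu[a]\ge\mu'[a](1-\rho(a))$, as required.

*Step 2: for every $a$, including the root, $D(a)\ge\sum_{c\text{ child of }a}D(c)$.*

We may assume $N'(a)>0$, since otherwise the sum is empty. Abbreviate $V=V(a)$, and similarly $V',N,N'$. By (4) and (5),
$$\sum_cD(c)=\mu'[a]^{1-1/p}\,N'\sum_c\frac{V'(c)^p-V(c)^p}{(N')^p}=\mu'[a]^{1-1/p}\,N'\big(1-(N/N')^p\big).$$
On the other hand,
$$D(a)=\mu'[a]^{1-1/p}\,V'\big(1-(V/V')^p\big).$$

If $a$ is not $\mathcal A$-active, then $V=N=0$, and the claim follows from $V'\ge N'$. Otherwise $V'-V=N'-N$; call this difference $t$. The function $\psi(z)=1-(1-z)^p$ is concave on $[0,1]$ with $\psi(0)=0$. Since $V'\ge N'$, it follows that $V'\psi(t/V')\ge N'\psi(t/N')$, which is the claim.

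*Step 3: summation.*

Put $\sigma(b)=D(b)-\sum_{c\text{ child of }b}D(c)$, which is nonnegative by Step 2. Then $D(a)=\sum_{b\succeq a}\sigma(b)$. By (6) and the hypothesis, $y'(a)\ge|b|-|a|+1$ whenever $\varnothing\ne a\preceq b$. Hence
$$\sum_{a\ne\varnothing}\frac{D(a)}{y'(a)}=\sum_b\sigma(b)\sum_{\varnothing\ne a\preceq b}\frac1{y'(a)}\le H_k\,D(\varnothing).$$
Finally, $D(\varnothing)=\lambda'\big(1-(\lambda/\lambda')^p\big)\le p(\lambda'-\lambda)$. Together with Step 1, this proves the lemma. ∎

### 4.3. Choosing the weights

We need all rewards to be at least $1$ and all values to be $O(k)$, although $\mathcal T$ may be exponentially large. We achieve both by weighting each node according to how much the equilibria themselves use it.

Set $p=2\ln n>1$ and $\delta=1/|\mathcal T|$. For $\pi\in[\delta,\delta+2m]^{\mathcal T}$, take $\omega_a=\pi_a^{1/p}$, and let $\mu^\pi_{v,u}$ be the equilibrium on $\mathcal A_{v,u}$ from Section 4.1. The map
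$$\pi\longmapsto\Big(\delta+\sum_{(v,u):\,v\sim u}\mu^\pi_{v,u}[a]\Big)_{a\in\mathcal T}$$
is continuous and sends this cube into itself. By Brouwer's theorem it has a fixed point. Fix such a $\pi$, and write $\mu_{v,u}$ and $\lambda_{v,u}$ for the resulting equilibria and their values.

Since $\pi_a\ge\mu_{v,u}[a]$, we have
$$\phi_a(\mu_{v,u}[a])\ge1\qquad\text{for all }a\text{ and all }(v,u). \tag{8}$$
Moreover, $\sum_a\pi_a\le1+2mk\le n^2k$. So (7) and Hölder's inequality give
$$\sum_a\mu_{v,u}[a]\le\lambda_{v,u}=\sum_a\pi_a^{1/p}\mu_{v,u}[a]^{1-1/p}\le(n^2k)^{1/p}k^{1-1/p}=ek. \tag{9}$$

Fix a vertex $v$ with incident edges $vu_1<\dots<vu_q$, where $q\ge1$. Write $\mu_i=\mu_{v,u_i}$ and $\lambda_i=\lambda_{v,u_i}$. By property 2 and (8), Lemma 7 applies to consecutive families. Using (9) and $pH_k\ge1$, we get
$$\begin{aligned}\sum_a\max_i\mu_i[a]&\le\sum_a\mu_1[a]+\sum_{i=1}^{q-1}\sum_a(\mu_{i+1}[a]-\mu_i[a])_+\\&\le\lambda_1+pH_k(\lambda_q-\lambda_1)\\&\le e\,p\,kH_k.\end{aligned}$$

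Corollary 6 now gives $m\le e\,n\,p\,kH_k$, that is,
$$d\le4e\,kH_k\ln n.$$
If $k\le d$, then $H_k\le1+\ln d$, and so $k\ge d/(4e(1+\ln d)\ln n)$. If $k>d$, this bound is trivial. As the edge-ordering was arbitrary, Theorem 2 follows. ∎

## 5. Proof of Theorem 3

In the middle sum of (3), each node $a$ occurs at most $\Delta$ times. This lets us use bounded rewards that vary appreciably only on an interval whose endpoints have ratio $O(\Delta)$.

**The rewards.** Put $R=4\Delta$ and $L=\ln R$. Given positive numbers $(\pi_a)_{a\in\mathcal T}$, define for $x\ge0$
$$\phi_a(x)=1+\frac1L\ln\frac{x+\pi_a}{x+\pi_a/R}.$$
This function is strictly decreasing, with values in $[1,2]$. On the interval $I_a=[\pi_a/R,\pi_a]$ it satisfies
$$|\phi_a'(x)|=\frac{\pi_a(1-1/R)}{L(x+\pi_a/R)(x+\pi_a)}\ge\frac1{6Lx}. \tag{10}$$

For probability measures $\mu$ on a nonempty antichain $\mathcal A$, put
$$F(\mu)=\sum_a\int_0^{\mu[a]}\phi_a(x)\,dx.$$
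Then $\sum_a\mu[a]\le F(\mu)\le2k$. The function $F$ is strictly concave, because $\mu[P]=\mu(P)$ for $P\in\mathcal A$. So it has a unique maximiser.

Since $\partial F/\partial\mu(P)=s_\mu(P)$, the first-order conditions say that this maximiser is an equilibrium. It depends continuously on $\pi$, by uniqueness, compactness of the simplex, and joint continuity of $F$ in $(\mu,\pi)$.

Let $\mu_{v,u}$ be the maximiser on $\mathcal A_{v,u}$, and put $\delta=1/(4|\mathcal T|)$. By Brouwer's theorem on $[\delta,\delta+\Delta]^{\mathcal T}$, we can choose $\pi$ so that
$$\pi_a=\delta+\sum_{v\sim\ell(a)}\mu_{v,\ell(a)}[a]\qquad\text{for all }a. \tag{11}$$
Corollary 6 then gives $m\le\sum_a\pi_a$.

**Reduction to a maximal inequality.** Let $\bar x$ denote the point of $I_a$ nearest to $x$, and put
$$g_a(x)=\sqrt{\bar x}-\sqrt{\pi_a/R},\qquad M_v=\sum_a\max_{u\sim v}g_a(\mu_{v,u}[a])^2.$$
We always have $0\le g_a(x)\le\sqrt x$. If $x\le\pi_a$, then also
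$$x\le2g_a(x)^2+2\pi_a/R.$$
The sum in (11) has at most $\Delta$ terms, each at most $\pi_a$. Hence
$$\pi_a\le\delta+\frac{\pi_a}2+2\sum_{v\sim\ell(a)}g_a(\mu_{v,\ell(a)}[a])^2.$$
Summing over $a$ gives $m\le\frac12+4\sum_vM_v$. Since $m\ge1$,
$$m\le8\sum_vM_v. \tag{12}$$

**Increments.** Let $\mu,\mu'$ be the maximisers on antichains $\mathcal A\subseteq\mathcal A'$. Write $x_a=\mu[a]$ and $x'_a=\mu'[a]$. Then
$$F(\mu')-F(\mu)=\sum_a\phi_a(x'_a)(x'_a-x_a)+\sum_a\int_{x_a}^{x'_a}\big(\phi_a(z)-\phi_a(x'_a)\big)\,dz.$$
The first sum equals $\mathbb E_{\mu'}s_{\mu'}-\mathbb E_\mu s_{\mu'}$. It is nonnegative, because $\mu'$ is an equilibrium on $\mathcal A'$ and $\mu$ is supported on $\mathcal A'$.

The $a$-th term of the second sum equals the integral of $|z-x_a|\,|\phi'_a(z)|$ over the interval between $x_a$ and $x'_a$. Restrict this integral to $I_a$, where $|z-x_a|\ge|z-\bar x_a|$. By (10), the term is at least
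$$\frac{(\bar x'_a-\bar x_a)^2}{12L\max(\bar x_a,\bar x'_a)}\ge\frac{\big(\sqrt{\bar x'_a}-\sqrt{\bar x_a}\big)^2}{12L}.$$
We conclude that
$$\sum_a\big(g_a(\mu'[a])-g_a(\mu[a])\big)^2\le12L\big(F(\mu')-F(\mu)\big). \tag{13}$$

**Chaining.** We finish with the classical dyadic argument of Rademacher and Menshov. Fix $v$ with incident edges $vu_1<\dots<vu_q$. Put
$$Z_i(a)=g_a(\mu_{v,u_i}[a]),\qquad F_i=F(\mu_{v,u_i}),$$
and set $Z_0=0$ and $F_0=0$. Then
$$\sum_a(Z_j(a)-Z_i(a))^2\le12L(F_j-F_i)\qquad(0\le i\le j\le q). \tag{14}$$
For $i\ge1$ this is (13). For $i=0$ it follows from $g_a(x)^2\le x$ and $\sum_a\mu[a]\le F(\mu)$.

Let $J=\lfloor\log_2\Delta\rfloor+1$. Let $\mathcal D$ be the set of dyadic intervals $(s2^t,(s+1)2^t]$, with integers $s,t\ge0$, that are contained in $(0,q]$. Every interval $(0,j]$ with integer $1\le j\le q$ is a disjoint union of at most $J$ members of $\mathcal D$. By Cauchy–Schwarz,
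$$\max_jZ_j(a)^2\le J\sum_{(i,j]\in\mathcal D}(Z_j(a)-Z_i(a))^2.$$

Sum over $a$ and apply (14). The members of $\mathcal D$ have at most $J$ different lengths, and for each length the differences $F_j-F_i$ telescope to at most $2k$. So $M_v\le24kLJ^2$. By (12),
$$d=\frac{2m}n\le384\,kLJ^2.$$
As $J\le\log_2 2\Delta$, this proves Theorem 3. ∎

## 6. Remaining questions

Theorems 1 and 2 leave a gap of a factor of order $\log n$, which we have not closed. We conjecture that $f(K_n)=\Theta(n/\log n)$.

We also do not know whether $f(G)\ge d/(\log d)^{O(1)}$ holds for all graphs of large average degree $d$, with no restriction on the order or the maximum degree.

## References

1. X. Bai, C. Coester and R. Cosson, *Unweighted layered graph traversal: passing a crown via entropy maximization*, arXiv:2404.16176.
2. M. Beckmann, C. B. McGuire and C. B. Winsten, *Studies in the Economics of Transportation*, Yale University Press, 1956.
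3. S. Bubeck, C. Coester and Y. Rabani, *Shortest paths without a map, but with an entropic regularizer*, arXiv:2202.04551.
4. M. Bucić, M. Kwan, A. Pokrovskiy, B. Sudakov, T. Tran and A. Z. Wagner, *Nearly-linear monotone paths in edge-ordered graphs*, Israel J. Math. 238 (2020), 663–685.
5. A. R. Calderbank, F. R. K. Chung and D. G. Sturtevant, *Increasing sequences with nonzero block sums and increasing paths in edge-ordered graphs*, Discrete Math. 50 (1984), 15–28.
6. V. Chvátal and J. Komlós, *Some combinatorial theorems on monotonicity*, Canad. Math. Bull. 14 (1971), 151–157.
7. R. L. Graham and D. J. Kleitman, *Increasing paths in edge ordered graphs*, Period. Math. Hungar. 3 (1973), 141–148.
8. M. Lavrov and P.-S. Loh, *Increasing Hamiltonian paths in random edge orderings*, Random Structures Algorithms 48 (2016), 588–611.
9. A. Martinsson, *Most edge-orderings of $K_n$ have maximal altitude*, arXiv:1605.07204.
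10. K. G. Milans, *Monotone paths in dense edge-ordered graphs*, arXiv:1509.02143.
11. V. Rödl, Master's thesis, Charles University, 1973.
12. *Polylogarithmic collective tree exploration*, preprint, arXiv:2609.26789.
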